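# Lower Bounds for Sparse Linear Systems and Matrix Norm Approximation via Multiples of the Determinant

Claude

*Autonomous unpublished manuscript*

## Abstract

A diagonally dominant linear system with $N$ nonzeros can be solved to constant accuracy in $\tilde O(N)$ arithmetic operations, whatever its condition number. For general sparse positive definite systems, the best known bound of this kind is $O(N^2)$. We give evidence that a polynomial gap is unavoidable, even if the matrix multiplication exponent is $\omega=2$. Let $\sigma\in[1,2]$ be the exponent of the general problem for randomized real RAM algorithms using arithmetic and comparisons. We prove the following.

1. Every $d\times d\times d$ tensor has asymptotic rank at most $d^{\sigma^2}$. A nearly linear time solver would therefore prove Strassen's asymptotic rank conjecture, and the Set Cover Conjecture implies $\sigma>1.043$.
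2. The algebraic analogue of the Set Cover Conjecture implies $\sigma\ge 3/2$.
3. Under the Set Cover Conjecture, approximating the nuclear norm of a well-conditioned sparse matrix to high accuracy takes $N^{2-o(1)}$ time. This exponent is optimal.

The first two bounds also hold for solving diagonally dominant systems exactly. They come from showing that a solver for one right-hand side implicitly performs $\sqrt N$ sparse matrix-vector computations.

## 1 Introduction

We study the cost of solving $Mx=b$ when $M$ is sparse and positive definite (PD). With $x^*=M^{-1}b$ and $\|x\|_M=\sqrt{x^\top Mx}$, we ask only for a vector $\tilde x$ such that

$$\|\tilde x-x^*\|_M\le\tfrac12\|x^*\|_M\qquad\text{or}\qquad\|M\tilde x-b\|\le\tfrac12\|b\|.\tag{1.1}$$

If $M$ has $N$ nonzeros, conjugate gradient (CG) achieves this in $O(N^2)$ operations. If $M$ is also diagonally dominant, $\tilde O(N)$ operations suffice [ST14]. Neither bound depends on the condition number $\kappa$.

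Much work has gone into enlarging the class of systems solvable in nearly linear time. For dense matrices with $k$ large singular values, Dereziński, Musco and Yang [DMY24] obtained $\tilde O(n^{2.065}+k^\omega)$ time, and Dereziński and Sidford [DS25] improved this to $\tilde O(n^2+k^\omega)$. The sparse version is posed in [ABB+26, §2.4]. All of these results pay extra for an arbitrary ill-conditioned part, which raises a more basic question.

**Problem 1.1.** *How many arithmetic operations are needed to solve an arbitrary PD system with $N$ nonzeros? Can it be done in $N^{1+o(1)}$?*

The lower bound in [DMY24, Theorem 7.1] embeds a dense system that is assumed to be hard. With $N$ nonzeros, this gives at most $N^{\omega/2}$. That is trivial if $\omega=2$, and it is at most $N^{9/8}$ given the recently announced bound $\omega\le9/4$ [OAI26]. We look for hardness that does not depend on the value of $\omega$.

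### 1.1 Main Results

Let $\sigma$ be the exponent of Problem 1.1, defined formally in Section 2. The asymptotic rank $\tilde R(T)$ of a tensor $T$ is the growth rate of the rank of its Kronecker powers. Strassen's asymptotic rank conjecture [Str94], in its extended form, says that $\tilde R(T)\le d$ for every $d\times d\times d$ tensor. The statement $\omega=2$ is one special case.

**Theorem 1.1 (Main result).** *Every $T\in\mathbb C^{d\times d\times d}$ satisfies*
$$\tilde R(T)\le d^{\sigma\omega/2}\le d^{\sigma^2}.$$
*In particular, $\sigma=1$ implies the extended asymptotic rank conjecture, and the Set Cover Conjecture implies $\sigma>1.043$.*

To our knowledge, this is the first superlinear lower bound for sparse linear systems from a standard conjecture outside linear algebra. Any $\sigma<4/3$ would already improve the exponent in Strassen's general bound $\tilde R(T)\le d^{2\omega/3}$ [Str88].

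The Set Cover Conjecture concerns Boolean algorithms. Its analogue for arithmetic circuits, stated in Section 2, gives a much larger exponent.

**Theorem 1.2.** *The algebraic Set Cover Conjecture implies $\sigma\ge3/2$.*

**Exact solutions of diagonally dominant systems.** Both theorems also hold for the exponent $\sigma_{\rm ex}$ of solving *exactly* a symmetric diagonally dominant system with $\kappa\le2$. Under either conjecture, the nearly linear time solvers for these systems cannot be made exact.

**Matrix norm estimation.** The algorithms of [MNS+18, DMY24, DS25] approximate the nuclear norm $\|A\|_1$ with a $\mathrm{poly}(1/\epsilon)$ dependence on the error. For $\kappa\le2$, a $\log(1/\epsilon)$ dependence is possible in $O(N^2\log(1/\epsilon))$ operations, by applying a polynomial approximation of $(A^\top A)^{1/2}$ to every basis vector. We show that the factor $N^2$ is needed. This result is an ordinary Boolean reduction.

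**Theorem 1.3.** *Assume the Set Cover Conjecture and let $\delta>0$. No randomized algorithm, given a matrix $A$ with $\kappa\le2$ and $N$ nonzero entries of $\beta$ bits, returns a value in $(1\pm\epsilon)\|A\|_1$ in time $N^{2-\delta}\,\mathrm{poly}(\beta,\log(1/\epsilon))$.*

**What is not proved.** Theorems 1.1 and 1.2 concern operation counts that do not depend on $\kappa$. They do not rule out an algorithm running in $\tilde O(N\log\kappa)$ time, and Remark 2.1 explains why no argument in our model could. The gap between $3/2$ and $2$ also remains open.

### 1.2 Our Techniques

**Looking inside the solver.** Let $C(x)$ be an $m\times m$ product of sparse matrices with $N$ variable entries $x$ in total, where $m\le\sqrt N$. Computing $C(x)$ column by column costs $mN$ operations. We add a dense $m\times m$ matrix of variables $W$, and write down a system with $O(N)$ nonzeros that is singular exactly when $f=\det(W+C(x))$ vanishes.

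The solver's output must blow up near $f=0$. So one of the polynomials that it divides by or branches on is a nonzero multiple $g$ of $f$.

**Using an unknown multiple.** The cofactor $g/f$ is arbitrary and may have exponential degree. General factoring results [Kal89, Bür04] lose polynomial factors in the degree of $f$, which we cannot afford. For a generic dense matrix, Andrews and Forbes [AF22] degenerate any multiple of the determinant to a product of principal minors, using row and column operations. Andrews [And22] deduced that such multiples are as hard as matrix multiplication. But row and column operations destroy sparsity.

We use that degeneration only to prove a qualitative fact: every homogeneous multiple of the determinant has a nonsingular Hessian somewhere. It follows that, near a generic point where $W+C(x)=0$, the gradient of $g$ determines all $m^2$ entries of $W+C(x)$ to first order. We then recover the Taylor expansion of $C$ one degree at a time, as in Hensel lifting. Each degree costs one evaluation of the gradient.

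**Encoding hard problems.** For Theorem 1.1, we write a Kronecker power of an arbitrary tensor as a product of sparse matrices. For Theorems 1.2 and 1.3, we write set cover on $n$ elements as the trace of a product of sparse matrices of dimension only $2^{n/2}$.

### 1.3 Additional Related Work

Kyng and Zhang [KZ17] reduce general sparse systems to several structured classes. Bafna and Vyas [BV21] derive hardness of approximate solving from the assumed hardness of rank computation. Both relate linear algebra problems to one another. Dereziński, Epperly and Meyer [DEM26] prove unconditional bounds for algorithms that access the matrix only through matrix-vector products. On the algorithmic side, Peng and Vempala [PV21] and Kelner [Kel26] improve the bit complexity of sparse solving, the latter to $\tilde O(nN\log(\kappa/\epsilon))$ in dimension $n$.

Reductions from matrix multiplication to dense problems go back to [BS83, BKL91]. The inequality $\omega\le2\sigma$ used in Theorem 1.1 is the dense case of our argument. It is a short step from [And22], and we do not count it among our contributions.

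The conflict between the asymptotic rank and Set Cover conjectures is due to Björklund and Kaski [BK24] and Pratt [Pra24]. Our encoding of set cover combines parity sieving [Kou08] with the matrix representation of Clifford algebras, which Włodarczyk [Wło19] used for subset convolution. Extracting cycle counts from matrix norms follows [MNS+18], where the reduction starts from triangle detection.

## 2 Preliminaries

**Computational Model.** A *computation tree* applies $+,-,\times,\div$ to inputs, real constants and earlier results, and branches on signs. Division by zero counts as failure. A *randomized algorithm* is a probability distribution over trees, and its cost is their maximum depth. Unrolling a real RAM program with these operations gives such a distribution. Unlike [DMY24], we do not allow square roots. CG and $LDL^\top$ factorization need none.

A *pattern* is a symmetric set of matrix positions that contains the diagonal. Algorithms may depend arbitrarily on the pattern. Let $s(N)$ be the least cost such that, for every pattern of size at most $N$, some algorithm achieves (1.1) with probability at least $1/2$, for every PD matrix $M$ supported on the pattern and every $b$. Put
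$$\sigma=\inf\{c\ge1: s(N)=O(N^c)\}.$$
Define $s_{\rm ex}$ and $\sigma_{\rm ex}$ in the same way, except that the output must equal $M^{-1}b$ and $M$ is promised to be diagonally dominant with nonpositive off-diagonal entries and $\kappa\le2$.

**Remark 2.1.** If $\|M\|\le1$, $\|M^{-1}\|\le\kappa$ and $\|b\|=1$, a tree of depth $O(N\log(N\kappa))$ can locate every input by binary search and store an answer at each leaf. Hence no polynomial gap in this model survives a factor of $\log\kappa$.

**Circuits.** For a tuple $\Phi$ of polynomials over $\mathbb C$, let $L(\Phi)$ be the least number of operations $+,-,\times$ needed to compute it from variables and constants. Let $L_\times(\Phi)$ be the least number when linear combinations are free. The *border* complexity $\underline L(\Phi)$ is the least $\ell$ such that $\Phi$ is a coefficientwise limit of tuples with $L\le\ell$, and $\underline L_\times$ is defined likewise. We write $\underline R$ for border rank.

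**Fact 2.2** (see [BS83], [BCS97, Chapters 7, 14, 15]).

1. Border complexity does not increase under limits, and it is subadditive under composition.
2. For a polynomial $g$ in $r$ variables, $\underline L(\nabla g)=O(\underline L(g)+r)$.
3. A bilinear map $\Phi$ with tensor $T$ satisfies $\tilde R(T)\le\underline R(T)\le2\underline L_\times(\Phi)$. Also $\tilde R(T^{\otimes r})=\tilde R(T)^r$, and $m\times m$ matrix multiplication has asymptotic rank $m^\omega$.

The border statements follow from their exact versions by continuity, since circuits of bounded cost have bounded degree.

**Set cover.** An instance asks whether $t\le n$ members of a given family of sets, each of size at most $\Delta$, cover $[n]$. The *Set Cover Conjecture* [CDL+16] says that for every $\delta>0$ there is a $\Delta$ for which no randomized algorithm runs in time $O((2-\delta)^n)$.

**Lemma 2.3** (Pratt [Pra24]). *Let $P_q=\sum x_Ey_Fz_G$, summed over ordered partitions of $[3q]$ into three sets of size $q$. The Set Cover Conjecture implies $\tilde R(P_q)\ge8^{q-o(q)}$.*

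A *signed partition polynomial* is any polynomial of the form
$$\Pi=\sum\pm\,y_{1,F_1}y_{2,F_2}\cdots y_{t,F_t},$$
summed over ordered partitions of $[n]$ into $t\le n$ possibly empty sets of size at most $\Delta$. Set $y_{i,F}=0$ whenever $F$ lies in no member of the given family. Then $\Pi$ remains nonzero exactly when a cover exists.

The *algebraic Set Cover Conjecture* says that for every $\delta>0$ there is a $\Delta$ for which no choice of signs gives $\underline L(\Pi)=O((2-\delta)^n)$ for all $n$ and $t$. This is our formulation of the conjecture for border circuits. We know no formal implication between it and the Boolean version.

## 3 Main Technical Results

Throughout, $X_1,\dots,X_k$ are matrices whose entries are zeros or distinct variables. There are at most $N$ variables, denoted by $x$, and the product
$$C(x)=X_1X_2\cdots X_k$$
is $m\times m$ with $2\le m\le\sqrt N$.

**Theorem 3.1 (Main technical result).** *Let $\ell=s(27N)+N$, or $\ell=s_{\rm ex}(27N)+N$. Then:*

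1. $\underline L_\times(C)=O(k\ell)$.
2. *For $R\ge m^2$ independent sets of variables,*
$$\underline L\big(C(x^{(1)}),\dots,C(x^{(R)})\big)=O\big(kR(\ell+kN+N^{1.38})\big).$$

We prove this in Sections 4 and 5. The proofs below use $s$ only through Theorem 3.1, so they apply to $\sigma_{\rm ex}$ as well.

**Proof of Theorem 1.1.** Taking two dense $m\times m$ factors in Theorem 3.1(1) gives $m^\omega=O(s(54m^2)+m^2)$. Hence $\omega\le2\sigma$, which is the second inequality.

For the first, define $\Gamma:\mathbb C^d\to\mathbb C^{d\times d}$ by $\Gamma(v)_{ij}=\sum_lT_{ijl}v_l$. Let $D=d^r$, and view $\Gamma_r=\Gamma^{\otimes r}$ as a map from $\mathbb C^D$ to $D\times D$ matrices. For $D\times D$ matrices of variables $P,Q$, define the $D\times D$ matrix $\Phi(P,Q)$ by
$$\Phi(P,Q)\,v=\Gamma_r^\top\big(P\,\Gamma_r(v)\,Q^\top\big).$$
Its $(l,l')$ entry is $\sum T^{\otimes r}_{ijl}\,T^{\otimes r}_{i'j'l'}\,P_{ii'}Q_{jj'}$. So $\Phi$ is the bilinear map with tensor $T^{\otimes2r}$.

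We now factor $\Phi$ into sparse matrices. The map $\Gamma_r$ is a product of $r$ matrices of the form $I\otimes\Gamma\otimes I$, each with at most $dD^2$ nonzeros. The same holds for $\Gamma_r^\top$.

Fix $\eta>0$ and a bilinear algorithm for $h\times h$ matrix multiplication with $\rho\le h^{\omega+\eta}$ products. It expresses the linear map $V\mapsto PV$ as a constant matrix, times a diagonal matrix of linear forms in $P$, times a constant matrix. Its $e$-th Kronecker power, with $e=\lceil\log_hD\rceil$, handles $D\times D$ matrices after padding. As above, this power splits into $2e+1$ factors, each with $O(\rho^e)=O(D^{\omega+\eta})$ nonzeros. The map $V\mapsto VQ^\top$ is treated in the same way.

Thus $\Phi$ is a product of $k=O(r)$ matrices with $N=O(rD^{\omega+\eta})$ nonzero entries, each a constant or a linear form. Apply Theorem 3.1(1) with $m=D$, and substitute these entries for $x$. The substitution is free in $\underline L_\times$, so
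$$\tilde R(T)^{2r}\le2\underline L_\times(\Phi)\le\mathrm{poly}(r)\,d^{\,r(\omega+\eta)(\sigma+\eta)}.$$
Letting $r\to\infty$ and then $\eta\to0$ gives $\tilde R(T)\le d^{\sigma\omega/2}$.

Finally, $P_q$ has dimension $\binom{3q}{q}\le(27/4)^q$. By Lemma 2.3, the Set Cover Conjecture forces $\sigma^2\ge\log8/\log(27/4)>1.088$, and so $\sigma>1.043$. ∎

### 3.1 Applications to Set Cover

Let $\mathsf X=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$. For $j\le q$, define the Jordan–Wigner matrices of dimension $D=2^q$:
$$\gamma_{2j-1}=\mathsf Z^{\otimes(j-1)}\otimes\mathsf X\otimes I,\qquad\gamma_{2j}=\mathsf Z^{\otimes(j-1)}\otimes\mathsf{XZ}\otimes I.$$
These are signed permutation matrices that pairwise anticommute and square to $\pm I$. For $F\subseteq U=[2q]$, let $\gamma_F$ be the ordered product of the $\gamma_j$ with $j\in F$. Then $\gamma_F\gamma_{F'}=\pm\gamma_{F\triangle F'}$.

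If $F\ne\emptyset$, some $\gamma_j$ anticommutes with $\gamma_F$: take $j\in F$ when $|F|$ is even, and $j\notin F$ otherwise. Hence $\operatorname{tr}\gamma_F=0$.

**Lemma 3.2.** *Let $2q\le n$ and $U'=[n]\setminus U$. For $\chi\in\{\pm1\}^{U'}$, write $\chi^F=\prod_{j\in F\cap U'}\chi_j$, and set*
$$B_i(\chi)=\sum_{F\subseteq[n],\,|F|\le\Delta}y_{i,F}\,\theta^{|F|}\,\chi^F\,\gamma_{F\cap U}.$$
*Then there is a signed partition polynomial $\Pi$ such that*
$$\frac1{2^{|U'|}D}\sum_\chi\chi^{U'}\operatorname{tr}\big(\gamma_U^{-1}B_1(\chi)\cdots B_t(\chi)\big)=\theta^n\,\Pi+O(\theta^{n+1}).\tag{3.1}$$

*Proof.* Expand the product and consider a tuple $(F_1,\dots,F_t)$. The trace kills it unless every element of $U$ is covered an odd number of times. The sum over $\chi$ does the same for $U'$. Each surviving tuple contributes $\pm\theta^{\sum|F_i|}\prod_iy_{i,F_i}$. The exponent is at least $n$, with equality exactly for partitions. ∎

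**Proof of Theorem 1.2.** Suppose $\sigma<3/2$, and fix $c$ with $\max\{\sigma,1.38\}<c<3/2$. Let $q$ be the largest even integer with $q\le2n/5$, and let $m=\sqrt D$.

Each trace in (3.1) is the sum of the traces of $m$ diagonal blocks of size $m\times m$. A block has the form
$$E^\top\gamma_U^{-1}B_1(\chi)\cdots B_t(\chi)E,$$
where $E$ selects $m$ consecutive coordinates. Every such $E$ is supported on a stack of $m$ copies of $I_m$. The matrices $B_i(\chi)$ have a common support of size at most $D(n+1)^\Delta$.

All blocks, for all $\chi$, are therefore evaluations of a single product $C(x)$ with $k=t+3$ and $N=D\cdot\mathrm{poly}(n)$. The inputs to each evaluation cost $D\cdot\mathrm{poly}(n)$ operations. The number of evaluations is $R=2^{n-2q}m$, which is at least $m^2$ because $q\le2n/5$.

By Theorem 3.1(2), for each fixed $\theta$ the left side of (3.1) has border complexity at most
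$$R\,D^c\,\mathrm{poly}(n)=2^{\,n-(3/2-c)q}\,\mathrm{poly}(n).$$
Dividing by $\theta^n$ and letting $\theta\to0$ gives the same bound for $\Pi$. Since $q\ge2n/5-2$, this is $O((2-\delta)^n)$ for some $\delta>0$ independent of $\Delta$. ∎

### 3.2 Applications to Matrix Norm Estimation

**Proof of Theorem 1.3.** Take a set cover instance, padded so that $n=2q$, and use Lemma 3.2 with $U'=\emptyset$. Set $y_{i,F}=0$ if $F$ lies in no member of the family, and choose the other values uniformly from $[3n]$. The integer $\Pi(y)$ is zero if there is no cover. Otherwise it is nonzero with probability at least $2/3$, by the Schwartz–Zippel lemma.

Write the product in (3.1) as $K=K_1\cdots K_k$, padding with identity matrices so that $k\ge4$ is even. For $\theta\le1$, each factor has norm at most $\Lambda=3n(n+1)^\Delta$. The coefficients of $\theta$ in (3.1) have total magnitude at most $\Lambda^t$. So for a suitable dyadic $\theta=2^{-\mathrm{poly}(n)}$, knowing $\operatorname{tr}K$ to within $\theta^n/4$ determines $\Pi(y)$.

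Let $Y_+$ be the skew-symmetric block matrix with $K_i$ in position $(i,i+1)$ and $-K_i^\top$ in position $(i+1,i)$, with indices modulo $k$. Define $Y_-$ in the same way after negating $K_1$. A closed walk of length at most $k$ on the $k$-cycle uses each edge an even number of times, unless it goes once around the cycle. Hence
$$\operatorname{tr}Y_+^j=\operatorname{tr}Y_-^j\quad(j<k),\qquad\operatorname{tr}Y_+^k-\operatorname{tr}Y_-^k=4k\operatorname{tr}K.$$

Let $A_\pm=I+\eta Y_\pm$ with $\eta\le1/(4\Lambda)$. Then $A_\pm^\top A_\pm=I-\eta^2Y_\pm^2$ and $\|Y_\pm\|\le2\Lambda$, so both matrices have condition number at most $2$. Expanding the square root gives
$$\|A_+\|_1-\|A_-\|_1=(-1)^{k/2}\binom{1/2}{k/2}\,4k\,\eta^k\operatorname{tr}K+O\big(kD(2\eta\Lambda)^{k+2}\big).$$
The binomial coefficient has magnitude $\Omega(k^{-3/2})$. We can therefore choose $\eta$, and then $\epsilon$, of size $2^{-\mathrm{poly}(n)}$ so that the two norm estimates determine $\operatorname{tr}K$ to the required accuracy.

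The matrices $A_\pm$ have $2^{n/2}\mathrm{poly}(n)$ nonzero entries of $\mathrm{poly}(n)$ bits. The assumed algorithm would thus decide set cover in time $2^{(1-\delta/2)n}\mathrm{poly}(n)$ for every $\Delta$. ∎

## 4 From a Solver to a Multiple of the Determinant

Let $W$ be a further $m\times m$ matrix of variables. Put
$$z=(W,x),\qquad S=W+C(x),\qquad f(z)=\det S.$$
The map $(W,x)\mapsto(S,x)$ is an invertible polynomial change of coordinates, so $f$ is irreducible.

**Lemma 4.1.** *For either choice of $\ell$ in Theorem 3.1, some nonzero multiple $g$ of $f$ has $\underline L(g)=O(\ell)$.*

We give the proof in four parts.

**Part 1: The sparse system.** To compute $Sv$, apply $X_k,\dots,X_1$ to $v$ and then add $Wv$. This takes one instruction $w_i=w'+z_iw''$ for each variable $z_i$, where $w'$ and $w''$ are entries of $v$, earlier values $w_j$, or zero. There are at most $2N$ instructions.

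Define a square matrix $A(z)$ acting on $(w,v)$. Its rows are the linear forms $w_i-w'-z_iw''$, followed by the $m$ output values. The block indexed by the instructions is unit lower triangular, and its Schur complement is $S$. Therefore $\det A=f$, and $\ker A$ is isomorphic to $\ker S$.

The matrix $A$ has at most $3N$ rows, each with at most three nonzeros. So $M(z)=A^\top A$ is supported on a fixed pattern of size at most $27N$, and its entries can be computed from $z$ in $O(N)$ operations. It is PD for all real $z$ with $f(z)\ne0$.

**Part 2: The output must blow up.** Parametrize real inputs by
$$S=\begin{pmatrix}S'&c\\ r^\top&r^\top S'^{-1}c+\tau\end{pmatrix},\qquad\zeta=(S',c,r,x),$$
where $\zeta$ ranges over a small ball around $(I,0,0,0)$. Call the resulting input $z(\zeta,\tau)$. It satisfies $f\ne0$ exactly when $\tau\ne0$.

At $\tau=0$, the kernel of $A$ is spanned by a unit vector $u(\zeta)$ that depends continuously on $\zeta$. Let $b$ be its value at the center. Shrink the ball so that $\langle u(\zeta),b\rangle\ge3/4$ throughout.

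Fix $\zeta$ and let $\tau\to0$. Then $M$ stays bounded and $Mu\to0$.

- The first guarantee in (1.1) implies $\|\tilde x\|_M^2\ge\frac14b^\top M^{-1}b\ge\frac14\langle u,b\rangle^2/(u^\top Mu)$.
- The second implies $\|Mu\|\,\|\tilde x\|\ge\langle u,M\tilde x\rangle\ge1/4$.

In both cases, acceptable outputs must satisfy $\|\tilde x\|\to\infty$.

**Part 3: Some intermediate value detects $f$.** Fix one tree of the solver and run it on $(M(z),b)$. Along each path, represent every value as a quotient $P/Q$ of polynomials in $z$ by the usual rules for fractions, without cancelling. Stop a path if it divides by the zero function. Each operation of the tree costs at most four ring operations, so every $P$ and $Q$ has $L=O(\ell)$.

Suppose that none of these finitely many polynomials is a nonzero multiple of $f$. The points $z(\zeta,0)$ are Zariski dense in the irreducible hypersurface $f=0$. Hence each nonzero $P$ or $Q$ restricts to a nonzero rational function of $\zeta$. For almost every $\zeta$, none of them vanishes at $z(\zeta,0)$.

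Near such a point, every tested value is identically zero or has constant sign. The tree follows a single path there, and it either fails or has bounded output. By Part 2, it violates (1.1) at $z(\zeta,\tau)$ for all sufficiently small $\tau\ne0$.

If this held for every tree, dominated convergence would show that the success probability, averaged over $\zeta$, tends to zero with $\tau$. But that probability is at least $1/2$ for every $\tau\ne0$. So some tree supplies the required $g$.

**Part 4: Exact solvers.** Now treat $b$, and the entries of a symmetric matrix $M$ on the pattern from Part 1, as independent variables. The matrices in the definition of $s_{\rm ex}$ contain an open subset of this space. By averaging, some path of some tree is correct on a set of positive measure. Its outputs $P_i/Q_i$ therefore equal $(M^{-1}b)_i$ as rational functions.

Let $Q=\prod_iQ_i$, so that $Q\ne0$ and $L(Q)=O(\ell)$. The vector $Qb$ equals $M$ times a polynomial vector. Thus $Q$ vanishes whenever $M$ is singular and $b$ is outside its range. By continuity it vanishes whenever $M$ is singular. The Nullstellensatz then shows that $\det M$ divides a power of $Q$.

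Choose $M_1$ and $b_1$ with $Q(M(0)+M_1,b_1)\ne0$. Let $g(z)$ be the lowest nonzero coefficient of $\epsilon$ in $Q(M(z)+\epsilon M_1,b_1)$. It is a limit of rescalings of this polynomial, so $\underline L(g)=O(\ell)$. Comparing lowest coefficients shows that $\det M(z)=f^2$ divides a power of $g$. Since $f$ is irreducible, it divides $g$. ∎

## 5 From a Multiple of the Determinant to the Product

### 5.1 Multiples of the Determinant Have Nonsingular Hessians

The degeneration in the next proof is the one used in [AF22, Proposition 3.5].

**Lemma 5.1.** *Let $m\ge2$, and let $p\ne0$ be a homogeneous polynomial on $\mathbb C^{m\times m}$ that is divisible by $\det$. Then $\nabla^2p(Z)$ is invertible for some $Z$.*

*Proof.* Let $d=\deg p\ge2$. In the projective space of forms of degree $d$, consider the set of multiples of $\det$ whose Hessian determinant vanishes identically. This set is closed. It is invariant under $p(S)\mapsto p(B_-SB_+)$, where $B_-$ and $B_+$ are invertible lower and upper triangular matrices.

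Suppose the set is nonempty. Borel's fixed point theorem [Bor91, Theorem 10.4] says that a connected solvable algebraic group acting on a nonempty projective variety has a fixed point. We may therefore assume that the substitutions above only rescale $p$.

The scaling factor is a character, hence a monomial in the diagonal entries of $B_-$ and $B_+$. A generic $S$ has an LDU factorization with pivots $\Delta_j/\Delta_{j-1}$, where $\Delta_j$ is the $j$-th leading principal minor. So, up to a constant,
$$p=\Delta_1^{e_1}\cdots\Delta_m^{e_m}$$
for some integers $e_j$. The minors are distinct irreducible polynomials, so all $e_j\ge0$ and $e_m\ge1$. In particular, $\lambda_i=\sum_{j\ge i}e_j$ is positive for every $i$.

The quadratic term of $\log p(I+V)$ is
$$-\frac12\sum_{i,j}\lambda_{\max(i,j)}V_{ij}V_{ji},$$
which is a nondegenerate form. Now suppose that $\nabla^2p(I)V=0$. Euler's identity $\nabla^2p(I)\,I=(d-1)\nabla p(I)$ gives $\langle\nabla p(I),V\rangle=0$. Since
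$$\nabla^2\log p=\frac{\nabla^2p}{p}-\frac{\nabla p\,\nabla p^\top}{p^2},$$
we get $\nabla^2\log p(I)V=0$, and hence $V=0$. Thus $\nabla^2p(I)$ is invertible, a contradiction. ∎

### 5.2 Proof of Theorem 3.1

**Part 1: Choosing the constants.** Take $g$ from Lemma 4.1. Write it in the coordinates $(S,x)$ as
$$\tilde g(S,x)=g(S-C(x),x)=\sum_{d\ge d_0}g_d(S,x),$$
where $g_d$ is homogeneous of degree $d$ in $S$ and $g_{d_0}\ne0$. Since $\det S$ is homogeneous and divides $\tilde g$, it divides every $g_d$.

Choose $a$ such that $p(S)=g_{d_0}(S,a)$ is nonzero. By Lemma 5.1, choose $Z$ such that $H=\nabla^2p(Z)$ is invertible. Define
$$G(W,x)=\nabla_Wg(W,x)=(\nabla_S\tilde g)(W+C(x),x).$$
By Fact 2.2(2), $\underline L(G)=O(\ell)$.

**Part 2: Lifting by one degree.** Expand $C(a+\xi)=\sum_{j=0}^kC_j(\xi)$ into homogeneous parts. Then $C_0$ is constant. Also $C_k=C$, because $C$ is homogeneous of degree $k$. We compute $C_1,\dots,C_k$ in order.

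Suppose $C_1,\dots,C_{j-1}$ are available. For nonzero constants $\epsilon$ and $\eta$, evaluate $G$ at
$$x=a+\epsilon\eta\,\xi,\qquad W=\epsilon^jZ-\sum_{i<j}(\epsilon\eta)^iC_i(\xi).$$
The terms of degree below $j$ cancel, leaving
$$W+C(x)=\epsilon^j\big(Z+\eta^jC_j(\xi)+O(\epsilon)\big).$$
Only $g_{d_0}$ contributes at the lowest order in $\epsilon$, so
$$\lim_{\epsilon\to0}\epsilon^{-j(d_0-1)}G(W,x)=\nabla p\big(Z+\eta^jC_j(\xi)\big)=\nabla p(Z)+\eta^jHC_j(\xi)+O(\eta^{2j}).$$
Consequently, coefficientwise in $\xi$,
$$C_j(\xi)=\lim_{\eta\to0}\lim_{\epsilon\to0}\ \eta^{-j}H^{-1}\Big(\epsilon^{-j(d_0-1)}G(W,x)-\nabla p(Z)\Big).\tag{5.1}$$

**Part 3: Total cost.** For fixed $\epsilon$ and $\eta$, the expression in (5.1) needs:

- one evaluation of $G$;
- $O(N+jm^2)$ linear operations;
- one multiplication by the constant $m^2\times m^2$ matrix $H^{-1}$.

By Fact 2.2(1), the border complexity of $(C_1,\dots,C_j)$ exceeds that of $(C_1,\dots,C_{j-1})$ by at most this cost.

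In $\underline L_\times$, only the evaluation of $G$ counts. Summing over $j\le k$ proves part (1).

For part (2), perform each step on all $R$ inputs together. They share the matrix $H^{-1}$, so its $R$ applications form $\lceil R/m^2\rceil$ products of $m^2\times m^2$ matrices. Since $\omega<2.38$ [CW90] and $m^2\le N$, these cost $O(RN^{1.38})$ operations. Each step therefore costs $O(R(\ell+kN+N^{1.38}))$, and there are $k$ steps. ∎

## References

[ABB+26] N. Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394.

[AF22] R. Andrews, M. Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. STOC 2022.

[And22] R. Andrews. On matrix multiplication and polynomial identity testing. FOCS 2022.

[BCS97] P. Bürgisser, M. Clausen, A. Shokrollahi. *Algebraic Complexity Theory*. Springer, 1997.

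[BK24] A. Björklund, P. Kaski. The asymptotic rank conjecture and the set cover conjecture are not both true. STOC 2024.

[BKL91] P. Bürgisser, M. Karpinski, T. Lickteig. Some computational problems in linear algebra as hard as matrix multiplication. *Comput. Complexity*, 1991.

[Bor91] A. Borel. *Linear Algebraic Groups*, 2nd ed. Springer, 1991.

[BS83] W. Baur, V. Strassen. The complexity of partial derivatives. *Theoret. Comput. Sci.*, 1983.

[Bür04] P. Bürgisser. The complexity of factors of multivariate polynomials. *Found. Comput. Math.*, 2004.

[BV21] M. Bafna, N. Vyas. Optimal fine-grained hardness of approximation of linear equations. ICALP 2021.

[CDL+16] M. Cygan et al. On problems as hard as CNF-SAT. *ACM Trans. Algorithms*, 2016.

[CW90] D. Coppersmith, S. Winograd. Matrix multiplication via arithmetic progressions. *J. Symbolic Comput.*, 1990.

[DEM26] M. Dereziński, E. Epperly, R. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842.

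[DMY24] M. Dereziński, C. Musco, J. Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv, 2024.

[DS25] M. Dereziński, A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724.

[Kal89] E. Kaltofen. Factorization of polynomials given by straight-line programs. In *Randomness and Computation*, 1989.

[Kel26] J. Kelner. Solving linear systems in $\tilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101.

[Kou08] I. Koutis. Faster algebraic algorithms for path and packing problems. ICALP 2008.

[KZ17] R. Kyng, P. Zhang. Hardness results for structured linear systems. FOCS 2017.

[MNS+18] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS 2018.

[OAI26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.

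[Pra24] K. Pratt. A stronger connection between the asymptotic rank conjecture and the set cover conjecture. STOC 2024.

[PV21] R. Peng, S. Vempala. Solving sparse linear systems faster than matrix multiplication. SODA 2021.

[ST14] D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.*, 2014.

[Str88] V. Strassen. The asymptotic spectrum of tensors. *J. Reine Angew. Math.*, 1988.

[Str94] V. Strassen. Algebra and complexity. First European Congress of Mathematics, 1994.

[Wło19] M. Włodarczyk. Clifford algebras meet tree decompositions. *Algorithmica*, 2019.
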